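# Phase separation and strict concavity of the flux for exclusion processes with site disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** The flux of TASEP with i.i.d. site disorder is known to have a plateau. We prove that the plateau is a phase separation, and that it is the only one. For every ergodic environment of bounded rates, the flux is strictly concave off the plateau. An extremal stationary state exists at every density outside the open plateau and at none inside it. Inside the plateau, the process converges to a mixture of the two boundary phases. For i.i.d. disorder the transition is of first order. All results except the last hold for $K$-exclusion, where strict concavity and the existence of stationary states at all densities are new even without disorder.

## 1. Introduction

Fix an integer $K\ge1$ and a stationary ergodic sequence of rates $\alpha=(\alpha_x)_{x\in\mathbb Z}$ in $[r,1]$, where $r>0$. Configurations are $\eta\in\{0,\dots,K\}^{\mathbb Z}$. Site $x$ carries a Poisson clock $\omega_x$ of rate $\alpha_x$. When it rings, a particle moves from $x$ to $x+1$, provided $\eta(x)>0$ and $\eta(x+1)<K$. The case $K=1$ is TASEP with site disorder. We write $P^\alpha,E^\alpha$ for probability and expectation given $\alpha$, and $P,E$ for their averages over $\alpha$.

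The *flux* $f(\rho)$ is the long-run current through a bond when the initial density is $\rho$. It is concave and symmetric about $K/2$. Let $f^*=\max f$, and let $[\rho_c,K-\rho_c]$ be the set where the maximum is attained.

A *stationary state* is a law of $(\alpha,\eta)$, with the given $\alpha$-marginal, that is invariant under the dynamics and under shifts.

### Previous results

- Seppäläinen [14] proved the hydrodynamic limit and the concavity of $f$. He asked whether there is a phase transition, and whether $f$ has a flat segment [15, Problem 4].
- Tripathy and Barma [17] predicted from simulations on a ring that disordered TASEP has a plateau. They predicted that the system is homogeneous at densities outside it and separates into two phases at densities inside it. See also Krug [8].
- Sly [16] proved that the plateau exists for $K=1$ and every nonconstant i.i.d. law. Bahadoran and Bodineau [1] found the dilute limit of $f$ under an assumption (H), which they conjectured always holds. They noted that strict concavity requires new ideas.
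- Bahadoran, Guiol, Ravishankar and Saada [2] showed that the extremal stationary states form a family $(\nu_\rho)_{\rho\in\mathcal R}$ indexed by density. The closed set $\mathcal R\subset[0,K]$ was left undetermined.

### New results

**Theorem 1.** The flux is strictly concave on $[0,\rho_c]$ and on $[K-\rho_c,K]$. If the rates are constant or periodic, then $\rho_c=K/2$, so $f$ is strictly concave on $[0,K]$.

For nonconstant i.i.d. rates, Sly's argument gives $\rho_c<K/2$ for every $K$ (Lemma 6).

**Theorem 2.**

(a) $\mathcal R=[0,\rho_c]\cup[K-\rho_c,K]$.

Put $\bar\nu_\rho=\nu_\rho$ for $\rho\in\mathcal R$. For $\rho_c<\rho<K-\rho_c$ put
$$\bar\nu_\rho=\frac{K-\rho_c-\rho}{K-2\rho_c}\,\nu_{\rho_c}+\frac{\rho-\rho_c}{K-2\rho_c}\,\nu_{K-\rho_c}.$$

(b) Suppose $(\alpha,\eta_0)$ is shift invariant and $\eta_0$ almost surely has density $\rho$. Then the law of $(\alpha,\eta_t)$ converges weakly to $\bar\nu_\rho$ as $t\to\infty$.

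(c) Let the rates be i.i.d. Consider the stationary process on a ring of $L$ sites with $n_L$ particles, where $n_L/L\to\rho$. The joint law of its rates and configuration converges locally to $\bar\nu_\rho$.

Thus, inside the plateau, a long window sees density $\rho_c$ or $K-\rho_c$ in the limit, and never $\rho$.

**Theorem 3.** Let $K=1$ and let the rates be i.i.d. and nonconstant. Then $f'(\rho_c-)>0$, so $f$ has a corner at each end of the plateau.

The proof of Theorem 3 also establishes (H); see Corollary 13. We do not determine the number or size of the domains on the ring, or whether $f$ is differentiable off the plateau.

### Method

Theorem 1 amounts to differentiability of a limit shape. Differentiability was recently proved for planar first-passage percolation by OpenAI [11], and for the i.i.d. corner growth model by Janjigian, Rassoul-Agha and Seppäläinen [7], using multiscale path counting. Those theorems do not cover our models. With disorder, the weights are correlated along entire columns and the shape does have a corner.

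Our proof takes a different route. Delaying all clocks to the right of a bond preserves the law of the model. We show that, if the shape had a corner in a nonvertical direction, a geodesic could adjust to such a delay optimally by a local change. Many local changes can be made at once, and this contradicts the corner.

Global shears were used to prove differentiability in continuous models by Bakhtin and Dow [3]. The perturbations in Section 4 are in the spirit of [5] and [9].

Throughout, $C$ and $c$ denote positive constants that may change from line to line.

## 2. Preliminaries

### 2.1 The variational formula

This is the variational approach of [14], written in terms of the clocks.

A *path* in $\mathbb Z\times\mathbb R$ is a finite chain of horizontal steps $(x,t)\to(x\pm1,t)$ and of vertical segments, traversed up or down. An upward segment from $(x,s)$ to $(x,t)$ carries the rings of $\omega_x$ in $(s,t]$. The *cost* of a path is $K/2$ times its number of horizontal steps, plus the number of distinct rings on its upward segments.

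A path is *directed* if it has no downward segments. Every path from $(x,s)$ to $(y,t)$, with $s\le t$, has a *directed version* of no greater cost. To obtain it, keep the parts of upward segments that reach times in $(s,t]$ for the first time, and join them by horizontal steps. Let $D$ denote the minimal cost between two points. A *geodesic* is a directed minimiser.

Define heights by $h_t(x)-h_t(x-1)=K/2-\eta_t(x)$, with $h(x)$ increasing by one at each jump from $x$. A ring of $\omega_x$ replaces $h(x)$ by
$$\min\{h(x)+1,\ h(x-1)+K/2,\ h(x+1)+K/2\}.$$
So $h$ increases along a directed path by at most its cost, and tracing minimisers backwards gives a path with equality. Hence
$$h_t(y)=\min_x\{h_0(x)+D((x,0),(y,t))\}.\tag{1}$$

Write $\mathbf 0=(0,0)$. By the subadditive ergodic theorem, $D(\mathbf 0,(\lfloor nx\rfloor,nt))/n$ converges almost surely and in $L^1$ to a limit $\mu(x,t)$. The limit is invariant under space-time shifts, hence deterministic. It is convex, homogeneous and $K/2$-Lipschitz in $x$. By time reversal it is even in $x$.

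By (1), if $\eta_0$ has density $\rho$, then $(h_t(0)-h_0(0))/t$ converges in $L^1$ to
$$f(\rho)=\inf_v\{\mu(v,1)+(\rho-K/2)v\}.$$
Equivalently,
$$\mu(x,t)=\max_{0\le\rho\le K}\{f(\rho)t+(K/2-\rho)x\}.\tag{2}$$

Put $m(x,y,t)=E^\alpha D((x,0),(y,t))$. This is nondecreasing and 1-Lipschitz in $t$, and time reversal makes it symmetric in $x,y$. Subadditivity therefore gives
$$m(x,y,t)\ge\tfrac12m(x,x,2t)\ge f^*t.\tag{3}$$
Since $m$ is continuous in $\alpha$, (3) holds for every $\alpha$ in the support of its law. Also $m(0,\lfloor nx\rfloor,nt)/n\to\mu(x,t)$ almost surely, locally uniformly in $(x,t)$.

### 2.2 Two estimates

We use Wu's inequality [18, Proposition 3.1]. Suppose that adding a point to a Poisson process changes a functional $\Phi$ by at most 1. Suppose also that the integral of the squared change against the intensity is at most $T$. Then
$$P(\Phi-E\Phi>s)\le\exp\big(-\tfrac s2\log(1+s/T)\big).\tag{4}$$

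**Lemma 4.** Fix $\alpha$.

(a) Let $(s_i,t_i]$, $1\le i\le I$, be disjoint subintervals of $[0,T]$. Let $x_i,y_i\in\mathbb Z$ and $0<\varepsilon\le1$. Then
$$P^\alpha\Big(\sum_i\big[m(x_i,y_i,t_i-s_i)-D((x_i,s_i),(y_i,t_i))\big]_+>\varepsilon T\Big)\le2^Ie^{-\varepsilon^2T/4}.$$

(b) Fix $M$, let $b$ be large in terms of $M$, and let $s\in[0,b)$. Consider directed paths over $[0,T]$ with one prescribed endpoint and at most $MT$ horizontal steps. Cut such a path at the times $s+b\mathbb Z$. Let $c_i$ be the cost of piece $i$, and $m_i$ the value of $m$ for its endpoints and duration. With probability tending to 1 as $T\to\infty$, uniformly in $\alpha$ and $s$, every such path satisfies
$$\sum_i(m_i-c_i)_+\le b^{-0.4}T.$$

*Proof.* An added ring changes a sum of the $D$'s in (a) by at most 1, and only if it lies on previously chosen geodesics. These have total intensity at most $T$. Apply (4) to each of the $2^I$ sub-sums. For (b), there are $I\le T/b+2$ pieces and at most $(CMb)^I$ sequences of endpoints. Take a union bound in (a). ∎

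The sum in (b) never exceeds $T$, so these bounds also control its expectation.

Call $\{x\}\times(j,j+1]$ a *unit interval*, and identify it with $(x,j)\in\mathbb Z^2$. There are at most $e^{Ck}$ connected sets of size at most $k$ containing the origin. Also $P(\mathrm{Poisson}(\lambda)\ge s)\le(e\lambda/s)^s$. A union bound gives the following.

**Counting bound.** For each $\varepsilon>0$ there is $\delta>0$ such that the following holds with probability at least $1-e^{-k}$. Every such connected set holds at most $Ck$ rings, and each of its subsets of size at most $\delta k$ holds at most $\varepsilon k$ rings.

### 2.3 Stationary states

We use these facts from [2, Propositions 3.1 and 3.2, Corollary 3.1].

- The stationary states are the mixtures $\int\nu_u\,\pi(du)$, with $\pi$ a probability measure on $\mathcal R$.
- Under $\nu_u$ the density is almost surely $u$. The mean current given $\alpha$ does not depend on $\alpha$ or on the bond, so it equals $f(u)$.
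- If two configurations are driven by the same clocks, then in any shift-invariant stationary law of the pair they are almost surely ordered.

Start the process as in Theorem 2(b). By Section 2.1, every Cesàro limit point of its laws is a stationary state whose mixing measure satisfies
$$\int u\,\pi(du)=\rho,\qquad\int f(u)\,\pi(du)=f(\rho).\tag{5}$$

For $\rho\in\mathcal R$, let $\psi(x)=E^\alpha[h_0(x)-h_0(0)]$ under $\nu_\rho$. This function is $K/2$-Lipschitz, and $\psi(x)/x\to K/2-\rho$ almost surely. Taking expectations in (1) gives
$$m(x,y,t)\ge f(\rho)t+\psi(y)-\psi(x).\tag{6}$$

### 2.4 Last-passage times

Start with all sites $x\le0$ full and all others empty, and let particles keep their order. Let $G(x,k)$ be the time at which the $k$th particle from the right leaves $x$. For $x\ge0$,
$$G(x,k)\le t\iff D(\mathbf 0,(x,t))\ge k+Kx/2.$$
By [14], $G(x,k)$ is distributed as the maximal weight of a lattice path from $(0,1)$ to $(x,k)$ with steps $(1,0)$, $(0,1)$ and $(-1,K)$. The vertex weights are independent exponentials, of rate $\alpha_y$ in column $y$. For $K=1$ the step $(0,1)$ is redundant.

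We use Sly's coupling [16]. Adding an independent nonnegative variable of mean $1/r-1/\alpha_y$ turns each weight into a rate-$r$ exponential. Let $\Gamma$ be the maximising path before the addition, and $G_r$ the passage time after it. Then
$$E^\alpha G(x,k)+E^\alpha\sum_{(y,j)\in\Gamma}\Big(\frac1r-\frac1{\alpha_y}\Big)\le EG_r(x,k).\tag{7}$$

**Lemma 5.** We have $f^*>0$. If $f$ is affine with slope $v\ge0$ on a nondegenerate interval, then $\mu(v,1)>Kv/2$.

*Proof.* Let $v_0=1/E[1/\alpha_0]$, and first let $0<v<v_0$ be arbitrary. Take $k=\lceil\varepsilon n\rceil$. A lattice path to $(n,k)$ has at most $k$ steps other than $(1,0)$. So there are at most $e^{C\varepsilon\log(1/\varepsilon)n}$ such paths, and each has mean weight at most $\sum_{y=0}^n1/\alpha_y+2k/r$. For small $\varepsilon$, Chernoff's bound gives $G(n,k)<n/v$ with probability tending to 1. Hence $\mu(v,1)>Kv/2$. The Lipschitz bound then gives $f^*=\mu(0,1)>0$.

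It remains to show that an affine piece has slope less than $v_0$. For $0<u\in\mathcal R$, constancy of the current gives
$$f(u)/v_0=\nu_u(\eta(0)>0,\ \eta(1)<K)\le u-\nu_u(\eta(0)>0,\ \eta(1)=K)<u.$$
The last inequality is strict because, with positive probability, some finite interval holds $K+1$ particles and finitely many rings pack them to the right. By (5), $f(\rho)<v_0\rho$ for all $\rho>0$. Concavity gives the claim. ∎

**Lemma 6.** For nonconstant i.i.d. rates, $\rho_c<K/2$.

*Proof.* Take $r$ to be the minimum of the support, and put $g=1/r-E[1/\alpha_0]>0$. The constant environment $r$ satisfies (3). So for $y>0$,
$$\lim_n EG_r(n,\lfloor yn\rfloor)/n\le(y+K/2)/f^*.$$
The path $\Gamma$ meets every column in $[0,n]$. By (7), the corresponding limit for $G$ is smaller by at least $g$. Thus $\mu(1,t)\ge f^*(t+g)$ for large $t$. By convexity and symmetry, $\mu(v,1)\ge f^*+f^*g|v|$ for all $v$. Hence $f(\rho)=f^*$ whenever $|\rho-K/2|\le f^*g$. ∎

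## 3. A corner makes geodesics straight

Sections 3–5 prove Theorem 1 by contradiction. Suppose $f$ is affine with slope $v$ on $[\rho_1,\rho_2]$, where $\rho_1<\rho_2$. By symmetry there are two cases to exclude.

- **Case A:** $v>0$.
- **Case B:** $v=0$ and the rates have period $q\ge1$.

Put $\mu_0=\mu(v,1)$, $\kappa=(\rho_2-\rho_1)/2$ and $p=(K-\rho_1-\rho_2)/2$. By (2),
$$\mu(x,t)\ge\mu_0t+p(x-vt)+\kappa|x-vt|.\tag{8}$$

Take any sequence of integer points $(n,T)$ with $T\to\infty$ and $n/T\to v$. Let $\gamma$ be a measurably chosen geodesic from $\mathbf 0$ to $(n,T)$, and let $F$ be its cost. Then $F/T\to\mu_0$ in $L^1$, and $F\le K|n|/2+\omega_0(0,T]$. Write $\gamma(t)$ for the position after all horizontal steps at time $t$.

Let $\mathbf j$ be uniform on $\{0,\dots,T-1\}$. In Case A, let $\mathbf x$ be uniform on $\{0,\dots,n-1\}$. Both are independent of everything else. Tightness and uniform integrability refer to the limit $T\to\infty$, which is always taken first.

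Fix a large integer $a$. In Case A, cut $\gamma$ at its first visits to the columns $a,2a,\dots,\lfloor n/a\rfloor a$. In Case B, cut it at the times $a,2a,\dots$. Let piece $k$ have displacement $a_k$, duration $d_k$ and cost $c_k$. Put
$$\mathrm{dev}_k=|a_k-vd_k|+|c_k-\mu_0d_k|.$$

**Lemma 7.** $\displaystyle\lim_{a\to\infty}\limsup_{T\to\infty}\frac1TE\sum_k\mathrm{dev}_k=0.$

*Proof.* Call a sum *negligible* if it has the property in the statement. We first show that the errors $\mathrm{err}_k=(\mu(a_k,d_k)-c_k)_+$ have negligible sum. Let $m_k$ be the value of $m$ for piece $k$.

In Case B, subadditivity and periodicity give $m_k\ge\mu(a_k,d_k)-Kq$. Now apply Lemma 4(b).

In Case A, shrink each piece's time interval to one with integer endpoints. This does not increase $D$, and it lowers $m_k$ by at most 2. Pieces whose interval disappears already satisfy $c_k\ge m_k-2$. There are $e^{O(T\log a/a)}$ possible lists of rounded intervals. By Lemma 4(a), $\sum(m_k-c_k)_+$ is negligible.

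Next fix $\varepsilon>0$ and put
$$\zeta_a(\alpha)=a^{-1}\sup_{d\ge0}\big[\mu(a,d)-\varepsilon d-m(0,a,d)\big]_+.$$
By (3), $m(0,a,d)\ge\mu(a,d)-Ka/2$. So $\zeta_a\le K/2$, and only $d\le Ka/(2\varepsilon)$ matters. Hence $E\zeta_a\to0$. By stationarity of $\alpha$,
$$E\sum_k(\mu(a_k,d_k)-m_k)_+\le\varepsilon T+nE\zeta_a+Ka/2,$$
where the last term covers the last piece. Since $\varepsilon$ is arbitrary, $\sum\mathrm{err}_k$ is negligible.

In both cases put $g_k=c_k-\mu_0d_k-p(a_k-vd_k)$. By (8), $g_k\ge\kappa|a_k-vd_k|-\mathrm{err}_k$. On the other hand,
$$\sum_k g_k=F-\mu_0T-p(n-vT)=o(T)\quad\text{in }L^1.$$
So $\sum|a_k-vd_k|$ and $\sum|g_k|$ are negligible, and the lemma follows. ∎

For $w>0$, consider $\gamma$ during $[iw,(i+1)w]$. Let $\mathrm{osc}_i(w)$ be the oscillation of $x-vt$ along this part, plus the oscillation of (accumulated cost) $-\,\mu_0t$.

In Case A, define for each column $x$:

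- $\sigma_x$, the time of the first visit of $\gamma$ to $x$;
- $\ell_x$, the time between its first and last visits to $x$;
- $N_x$, the number of rings of $\omega_x$ within time 1 of a visit of $\gamma$ to $x$.

**Corollary 8.**

(i) $\lim_{w\to\infty}\limsup_T T^{-1}E\sum_i\mathrm{osc}_i(w)=0$.

In Case A the following also hold.

(ii) $\ell_{\mathbf x}$ is tight.

(iii) For every $\varepsilon>0$ there is $M$ such that, for any events $B_j$,
$$\limsup_TP(B_{\lfloor\sigma_{\mathbf x}\rfloor})\le\varepsilon+M\limsup_TP(B_{\mathbf j}).$$

(iv) $N_{\mathbf x}$ is uniformly integrable.

*Proof.* Fix $\varepsilon<1/2$. Call a piece *regular* if it is not the last piece and $\mathrm{dev}_k\le\varepsilon a$. A regular piece has duration between $a/C$ and $Ca$, and cost at most $Ca$. Every piece satisfies $d_k+c_k\le C(a+\mathrm{dev}_k)$. Let $Z$ be the total duration plus cost of the irregular pieces. By Lemma 7, $\limsup_TEZ/T\le\varepsilon$ for large $a$.

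Part (i) follows from $\sum_i\mathrm{osc}_i(w)\le C(aT/w+\varepsilon T+Z)$.

In Case A, a regular piece $k$ stays within $Ca$ columns of $ka$. Call $x$ *ordinary* if no irregular piece visits it and all pieces with $|k-x/a|\le C$ are regular. At most $C(Z+a)$ columns are not ordinary, and ordinary columns have $\ell_x\le Ca$. This gives (ii).

A unit time interval meets at most two regular pieces. So it contains $\sigma_x$ for at most $Ca$ ordinary columns. This gives (iii).

For (iv), take the unit intervals that come within time 1 of a visit of $\gamma$ to their column. They form a connected set of size at most $C(T+F)$. By the counting bound, $T^{-1}\sum_xN_x$ is bounded in $L^2$. Hence $S=\{x:N_x>M\}$ satisfies $E|S|\le CT/M$.

At most $C(Z+a|S|+a)$ of these unit intervals lie in columns of $S$. Choose $\varepsilon$ small, then $a$ and $M$ large. This number is then an arbitrarily small multiple of $T$, outside an event of arbitrarily small probability. The second part of the counting bound, with the $L^2$ bound, makes $T^{-1}E\sum_{x\in S}N_x$ arbitrarily small. ∎

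## 4. Near-geodesics keep meeting the geodesic

An *$H$-near-geodesic* is a directed path from $\mathbf 0$ to $(n,T)$ whose cost exceeds the minimum by at most $H$. Let $W_H(j)$ be the largest value of $|y-\gamma(j)|$ over all points $(y,t)$ of $H$-near-geodesics with $j\le t\le j+1$.

**Lemma 9.** For every $H$, $W_H(\mathbf j)$ is tight.

*Proof.* The idea is that removing a few rings from a long thin box barely changes the law of the clocks, yet it gives a large advantage to a path that runs the length of the box. Fix $\varepsilon>0$.

*Cells.* Let $w$ be a large integer. Let $U$ be an independent random offset, uniform modulo $w$. The *cells* in *row* $i$ are the sets
$$\{(x,t):\ iw<t\le(i+1)w,\quad kw\le x-vt-U<(k+1)w\},\qquad k\in\mathbb Z.$$
Each cell has total clock intensity at most $w^2$.

By Lemma 5 we can fix $c_0>0$ with $\mu_0-Kv/2>(1+K/2)c_0$. Call row $i$ *useful* if $\mathrm{osc}_i(w)\le c_0w$ and, along $\gamma$ during $[iw,(i+1)w]$, the quantity $x-vt-U$ stays at distance more than 2 from $w\mathbb Z$.

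In a useful row, $\gamma$ stays in one cell. Suppose that cell is emptied of rings, and replace this part of $\gamma$ by a rounded straight line. The new part stays in the cell and saves at least $(\mu_0-Kv/2-(1+K/2)c_0)w$.

Choose $w$ so large that this saving exceeds $H$ and the expected fraction of rows that are not useful is below $\varepsilon$. This is possible by Corollary 8(i), since given $\gamma$ the distance condition fails with probability at most $(\mathrm{osc}_i(w)+4)/w$.

*Boxes.* Choose positive $A,\zeta,\beta$, in this order, so that
$$e^{-A/2}\le\varepsilon,\qquad32\zeta^\varepsilon<1,\qquad\exp(2A^2\beta e^{w^2})-1\le\zeta^2.$$
Group the cells into *boxes*, $M$ rows high and $B=\lceil\beta M\rceil$ cells wide. Take $U$ uniform on $[0,Bw)$. A *slab* is a horizontal layer of boxes. There are $I=\lfloor T/(Mw)\rfloor$ full slabs. By Corollary 8(i) we can take $M>A+1/\beta$ so large that, for large $T$,
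$$E\sum_i\frac{\mathrm{osc}_i(Mw)}{Bw}\le\varepsilon I.\tag{9}$$
Call a slab *good* if $\gamma$ stays in one of its boxes and at least half of its rows are useful. The expected fraction of slabs that are not good is at most $C\varepsilon$.

*Resampling.* Condition on $\alpha$ and $U$. In each box $Q$, empty each cell independently with probability $\delta=A/M$. Call the resulting configuration $\omega'_Q$.

If a cell is empty with probability $p_0$ under the original law, the density of its new law has second moment
$$1+\delta^2(1/p_0-1)\le1+\delta^2e^{w^2}.$$
For the whole box the second moment is at most $\exp(2A^2\beta e^{w^2})$. So the two laws are within $\zeta$ in total variation.

Independently for each box, construct $\omega''_Q$ with the original law, so that $\omega''_Q=\omega'_Q$ except with probability at most $\zeta$. Say that $Q$ *fails* if they differ.

Let $k_i$ be the horizontal index of the box containing $\gamma$ at the end of slab $i$. By (9), $\sum|k_i-k_{i-1}|\le2I$ with probability at least $1-\varepsilon$. There are at most $16^I$ such sequences. The probability that any of them contains more than $\varepsilon I$ failed boxes is at most $32^I\zeta^{\varepsilon I}$, which tends to 0.

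In a good slab, the probability that no cell of $\gamma$ in a useful row is selected for emptying is at most $e^{-A/2}$. Call a slab *successful* if it is good, such a cell is selected, and the box of $\gamma$ does not fail. The expected fraction of successful slabs is at least $1-C\varepsilon$.

*Comparison.* Let $\mathcal A_Q$ be the following event: some directed path from $\mathbf 0$ to $(n,T)$ stays in $Q$ throughout its slab, and is cheaper by more than $H$ than every such path that avoids $Q$. For different boxes of one slab these events are disjoint. On $\mathcal A_Q$, every $H$-near-geodesic meets $Q$.

Let $\omega^Q$ be $\omega$ with its restriction to $Q$ replaced by $\omega''_Q$. It has the same law as $\omega$. If the slab is successful and $Q$ is the box of $\gamma$, then $\omega^Q\in\mathcal A_Q$. Indeed, the modified $\gamma$ costs less than $F-H$, while paths avoiding $Q$ still cost at least $F$. Summing over the boxes of the slab,
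$$P\Big(\bigcup_Q\mathcal A_Q\Big)=\sum_QP(\omega^Q\in\mathcal A_Q)\ge P(\text{the slab is successful}).$$

So with probability at least $1-C\varepsilon$, each of the two slabs adjacent to the slab of $\mathbf j$ contains a box met by all $H$-near-geodesics, including $\gamma$. The cost of $\gamma$ in these three slabs is tight, by Markov's inequality.

Between its visits to the two boxes, a near-geodesic costs at most $H$ more than moving horizontally to $\gamma$, following $\gamma$, and moving back. This bounds its cost there, and hence its distance from $\gamma(\mathbf j)$, by a tight quantity. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

**Proposition 10.** Fix $H$. Let $B_{j,R}$ be the event that some $H$-near-geodesic shares no vertical segment of positive length with $\gamma$ during $[j,j+R]$. Then
$$\lim_{R\to\infty}\limsup_{T\to\infty}P(B_{\mathbf j,R})=0.$$

*Proof.* Fix $\varepsilon>0$. Given an integer $b$, put
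$$H_1=(K+1)b,\qquad H'=H+H_1,\qquad H''=H'+H_1.$$
Call an integer time $k$ *tame* if:

1. $W_H(k)\le b$, and $\{\gamma(k)\}\times(k,k+1]$ holds at most $b$ rings;
2. $W_{H''}(k)\le b'$;
3. during $(k,k+1]$ there are at most $b''$ rings within $b'$ columns of $\gamma(k)$.

By Lemma 9 and the counting bound, we can choose $b,b',b''$, in this order, so that $\mathbf j$ is tame with probability at least $1-\varepsilon$ for large $T$.

Fix a window $[j,j+R]\subset[0,T]$. For $j\le k<j+R$ and $z\in\mathbb Z$, let $\mathcal E_{k,z}$ be the event that both of the following hold:

- every $H'$-near-geodesic spends more than half of $[k,k+1]$ in column $z$;
- some two $H'$-near-geodesics share no vertical segment during $[j,j+R]\setminus[k,k+1]$.

These events are pairwise disjoint.

Suppose that $B_{j,R}$ holds, witnessed by $\gamma'$, that $k$ is tame, and that $\gamma(k)=z$. Split $(k,k+1]$ into $M>4(Kb'+b+H')$ equal parts. In each part, and in each column $y$ with $0<|y-z|\le b'$, add one uniformly placed ring. We claim that the new configuration lies in $\mathcal E_{k,z}$.

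Reroute $\gamma$ and $\gamma'$ along column $z$ during $[k,k+1]$. Their new costs are at most $F+H_1$ and $F+H'$. So the new minimum lies in $[F,F+H_1]$, and the two rerouted paths give the second property.

Any new $H'$-near-geodesic was an $H''$-near-geodesic before the addition. It therefore stays within $b'$ of $z$ during $[k,k+1]$. Suppose it spends at most half of this time in column $z$. Then in at least $M/2$ of the parts it takes a horizontal step or meets an added ring, for a total cost of at least $M/4$. The route along column $z$ costs at most $Kb'+b$, which saves more than $H'$. This contradiction proves the claim.

The law after the addition has density $\prod_i n_i/\lambda_i$ with respect to the original law. Here $n_i$ and $\lambda_i\ge r/M$ are the ring count and the intensity of the $i$th small interval. By condition 3, on the configurations we produce this density is at most
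$$\Lambda=((b''+1)M/r)^{2b'M}.$$
Hence
$$P(B_{j,R},\ k\text{ tame},\ \gamma(k)=z)\le\Lambda P(\mathcal E_{k,z}).$$
Sum over $k$ and $z$, using disjointness, and average over $j$. This gives $\limsup_TP(B_{\mathbf j,R})\le\varepsilon+\Lambda/R$. ∎

## 5. The shear argument: proof of Theorem 1

Write $u(n,T)=ED(\mathbf 0,(n,T))$.

### Case A

Let $\theta=1/v$. By (8), the convex function $t\mapsto\mu(1,t)$ has one-sided derivatives $J_-<J_+$ at $\theta$. As $n\to\infty$, the average of $u(n,T+1)-u(n,T)$ over $(\theta-\delta)n\le T\le\theta n$ tends to a chord slope, which is at most $J_-$. A diagonal choice therefore gives $T=T_n$ with $T/n\to\theta$ and
$$\limsup_n\,[u(n,T+1)-u(n,T)]\le J_-.\tag{10}$$

For $X\subset\{0,\dots,n-1\}$, define the *$X$-sheared model* as follows. The clocks are unchanged. For $x\in X$, horizontal steps between columns $x$ and $x+1$ now join $(x,t+1)$ to $(x+1,t)$. We call this pair of columns the *cut* at $x$. Let $F^X$ be the minimal cost from $\mathbf 0$ to $(n,T)$ in this model.

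Add $\#\{x\in X:x<y\}$ to the time coordinate in each column $y$. This restores the ordinary geometry and preserves the law of the clocks given $\alpha$. Therefore
$$EF^X=u(n,T+|X|).\tag{11}$$

For $X=\{x\}$, write $F^x$ for the cost and $\gamma^x$ for the chosen geodesic. Let $N'_x,\ell'_x$ be the analogues of $N_x,\ell_x$ for $\gamma^x$. They have the law of $N_x,\ell_x$ for the endpoint $(n,T+1)$. So Corollary 8 applies to them.

A path in either model can be *repaired* into a path in the other, by inserting a unit vertical segment in column $x$ at each crossing of the cut. Consequently
$$-N'_x\le F^x-F\le N_x.\tag{12}$$
Moreover, the directed version of the repaired $\gamma^x$ is an $(N_x+N'_x)$-near-geodesic.

Call $x$ *$R$-local* if there are a portion of $\gamma$ and a path with the same endpoints in the $\{x\}$-sheared model such that:

- the portion contains all crossings of the cut by $\gamma$;
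- both stay within $R$ columns of $x$;
- the cost of the sheared path minus the cost of the portion is at most $F^x-F$.

**Claim.** $\lim_{R\to\infty}\liminf_nP(\mathbf x\text{ is }R\text{-local})=1$.

*Proof.* Each choice below discards an event of arbitrarily small probability for $x=\mathbf x$.

Choose $H$ so that $N_x+N'_x$, $\ell_x$ and $\ell'_x$ are at most $H$. Put $j=\lfloor\sigma_x\rfloor$. By Proposition 10 and Corollary 8(iii), choose an integer $S>H+2$ so that every $H$-near-geodesic shares a vertical segment with $\gamma$ in each of the windows
$$[j-4S,j-3S],\quad[j-2S,j-S],\quad[j+S,j+2S],\quad[j+3S,j+4S].$$
Apply this to the directed version of the repaired $\gamma^x$. We obtain common points $z_1,\dots,z_4$, one in each window.

Since $\ell_x\le H$, the points $z_1,z_2$ lie strictly left of column $x$, and $z_3,z_4$ lie strictly right of it. The repair added segments only in column $x$. So all four points lie on $\gamma^x$, in this order.

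The path $\gamma^x$ visits column $x$ between $z_2$ and $z_3$. Since $\ell'_x<S$, it does not visit that column before $z_1$ or after $z_4$. Its two outer portions are therefore ordinary paths, and they cost at least as much as the corresponding portions of $\gamma$. So between $z_1$ and $z_4$, the cost of $\gamma^x$ minus that of $\gamma$ is at most $F^x-F$.

The cost of $\gamma$ during $[j-4S,j+4S]$ is tight, by Markov's inequality and Corollary 8(iii). Both middle portions thus have tight cost, and both visit column $x$. So they stay within $R$ columns of $x$ when $R$ is large. ∎

Now let $X$ be a residue class modulo $3R$ in $\{0,\dots,n-1\}$. At each $R$-local $x\in X$, replace the portion of $\gamma$ by its sheared counterpart. These replacements occupy disjoint sets of columns and cross no other cut. At the remaining cuts, repair $\gamma$. By (12),
$$F^X-F\le\sum_{x\in X}\Big[F^x-F+(N_x+N'_x)\mathbf 1\{x\text{ is not }R\text{-local}\}\Big].$$
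Take expectations, sum over the $3R$ residue classes, divide by $n$, and let $n\to\infty$. By (10) and (11),
$$J_+\le3R\Big[\mu\big(1,\theta+\tfrac1{3R}\big)-\mu(1,\theta)\Big]\le J_-+\limsup_nE\big[N_{\mathbf x}+N'_{\mathbf x};\ \mathbf x\text{ is not }R\text{-local}\big].$$
By the claim and uniform integrability, the last term tends to 0 as $R\to\infty$. This contradicts $J_-<J_+$.

### Case B

Now we shear in space. The function $x\mapsto\mu(x,1)$ has one-sided derivatives $p_-<p_+$ at 0. As in (10), choose $n=o(T)$ with
$$\limsup_T\,[u(n+q,T)-u(n,T)]\le qp_-.$$

For a set $X$ of integer times in $(0,T)$, let a path that reaches time $j\in X$ in column $y$ continue from column $y-q$. By periodicity, the minimal cost satisfies $EF^X=u(n+q|X|,T)$. A repair at time $j$ consists of $q$ horizontal steps. Hence $|F^j-F|\le Kq/2$, and the repaired sheared geodesic is a $Kq$-near-geodesic.

By Proposition 10, this path meets $\gamma$ during both $[j-2R,j-R]$ and $[j+R,j+2R]$, except with probability $\varepsilon_R$ for $j=\mathbf j$, where $\varepsilon_R\to0$. When it does, replacing the portion of $\gamma$ between the meeting points changes the cost by at most $F^j-F$.

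Make these replacements along a residue class modulo $5R$, and repair at the other cuts. Summing over residue classes as before gives
$$qp_+\le5R\big[\mu(q/(5R),1)-\mu(0,1)\big]\le qp_-+Kq\,\varepsilon_R.$$
This is impossible for large $R$. Theorem 1 is proved. ∎

## 6. Phase separation: proof of Theorem 2

**Lemma 11.** If $\rho_1<\rho_2<\rho_3$ all lie in $\mathcal R$, then $f$ is not affine on $[\rho_1,\rho_3]$.

*Proof.* We show that second-class particles overtake third-class particles at a positive rate.

Drive three configurations with laws $\nu_{\rho_i}$ by the same clocks, and take a Cesàro limit. This gives a shift-invariant stationary coupling, which by Section 2.3 satisfies $\eta^1\le\eta^2\le\eta^3$. Put
$$a_x=\eta^2(x)-\eta^1(x),\qquad b_x=\eta^3(x)-\eta^2(x).$$

Let $I_i$ indicate that $\eta^i$ would jump at a ring of $\omega_0$. Put $\delta=I_2-I_1$ and $\delta'=I_3-I_2$. On any finite interval containing 0 and 1, this ring changes $\Pi=\sum_{x<y}a_xb_y$ by
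$$\Delta=\delta'(a_0-\delta)-\delta b_1.$$
If $\delta=-1$, then $\eta^2(1)=K$, so $b_1=\delta'=0$. If $\delta'=1$, then $\eta^2(0)=0$, so $a_0=\delta=0$. Otherwise $\delta\ge0\ge\delta'$. In every case $\Delta\le0$.

We claim that $\lambda=-E[\alpha_0\Delta]$ is positive. With positive probability, some finite interval has $\Pi>0$. A finite sequence of rings inside the interval packs all three configurations to its right end, and then $\Pi=0$. So rings that decrease $\Pi$ occur with positive probability. Stationarity and shift invariance give $\lambda>0$.

Let $U_t(x)$ be the number of jumps from $x$ in $\eta^2$ up to time $t$, minus the number in $\eta^1$. Define $V_t(x)$ likewise for $\eta^3$ and $\eta^2$. Consider
$$\Phi_t=a_0(t)V_t(0)-b_1(0)U_t(0).$$
A ring of $\omega_0$ changes $\Phi_t$ by $\delta'(a_0-\delta)-\delta V_t(0)-\delta b_1(0)$. A ring of $\omega_{-1}$ affects only $a_0$, and by shift invariance its contribution to the mean drift is $E[\alpha_0\delta V_t(1)]$. Since $b_1(t)=b_1(0)+V_t(0)-V_t(1)$, the total mean drift is $E[\alpha_0\Delta]$. Thus $E\Phi_t=-\lambda t$.

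Divide by $t$ and use the $L^1$ convergence of the currents. We obtain
$$(\rho_2-\rho_1)\big(f(\rho_3)-f(\rho_2)\big)-(\rho_3-\rho_2)\big(f(\rho_2)-f(\rho_1)\big)=-\lambda<0.\qquad∎$$

**Proof of (a).** For each $\rho$ there is a measure $\pi$ on $\mathcal R$ satisfying (5). Equality in Jensen's inequality forces $f$ to be affine on the convex hull of its support. By Theorem 1, that hull is a point or lies in the plateau.

If $\rho$ is not interior to the plateau, it follows that $\pi=\delta_\rho$, so $\rho\in\mathcal R$. In particular $\rho_c$ and $K-\rho_c$ lie in $\mathcal R$. Lemma 11 then excludes every density between them.

The same reasoning shows:
$$\text{a stationary state with mean density }\rho\text{ and mean current at least }f(\rho)\text{ equals }\bar\nu_\rho.\tag{13}$$

**Proof of (b).** By (5) and (13), the laws converge to $\bar\nu_\rho$ in the Cesàro sense. It remains to show that they have only one limit point.

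We use the theorem of Mountford [10] and Ramírez and Varadhan [12]. For a particle system on $\mathbb Z$ with finite local state space and bounded finite-range rates, every weak limit point as $t\to\infty$ is invariant. Hence, for each $\alpha$, each $s$ and each continuous $\varphi$,
$$E^\alpha\varphi(\alpha,\eta_{t+s})-E^\alpha\varphi(\alpha,\eta_t)\to0.$$
Averaging over $\alpha$, every limit point is a stationary state $\int\nu_w\,\pi(dw)$. The same reasoning applies to coupled pairs.

Fix $u\in\mathcal R$. Run $\xi_t$ from $\nu_u$ with the same clocks, with $\xi_0$ independent of $\eta_0$ given $\alpha$. Discrepancies are never created, so $E|\eta_t(0)-\xi_t(0)|$ decreases to a limit. Every limit point of the coupled process is ordered. Hence this limit equals $\int|w-u|\,\pi(dw)$ for every limit point $\pi$.

The function $u\mapsto\int|w-u|\,\pi(dw)$ is thus determined on $\mathcal R$, and it is affine on the gap of $\mathcal R$. It therefore determines $\pi$.

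**Proof of (c).** Every local limit point is a stationary state of mean density $\rho$. Let $J_L$ be the stationary current on the ring, given the rates. By (13), it suffices to prove that $\liminf J_L\ge f(\rho)$ almost surely. By reflection and particle–hole exchange we may assume $n_L\le KL/2$. We may also assume $\rho>0$.

Lift the rates and clocks periodically to $\mathbb Z$. Heights then satisfy $h(x+L)=h(x)+p_LL$, where $p_L=K/2-n_L/L\ge0$. Formula (1) and Lemma 4 remain valid, because a directed path meets each ring at most once. Write $m_L$ for the corresponding means.

Fix $0<u<\min(\rho,\rho_c)$ and $0<\varepsilon<(\rho-u)/3$. Let $\psi$ be the function in (6) for $\nu_u$. On $[0,L]$ put
$$\tilde\psi=\min\{\max\{\psi,\varepsilon L\},\ (\varepsilon+p_L)L\},$$
and extend it by $\tilde\psi(x+L)=\tilde\psi(x)+p_LL$. For some $\delta>0$ and all large $L$, this function is constant within distance $3\delta L$ of each multiple of $L$.

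For fixed $b$ and large $L$, we claim that
$$m_L(x,y,b)\ge f(u)b+\tilde\psi(y)-\tilde\psi(x)-1\quad\text{for all }x,y.\tag{14}$$
A geodesic strays from the interval between $x$ and $y$ by at most $\omega_x(0,b]/K$ columns. So when $|y-x|\le\delta L$, changing rates or clocks farther than $\delta L/2$ from that interval changes the mean by $o(1)$. There are three cases.

- If $|y-x|\le\delta L$ and $x$ is within $2\delta L$ of $L\mathbb Z$, then $\tilde\psi(y)=\tilde\psi(x)$. Apply (3), which holds because the periodic rate sequence lies in the support of the i.i.d. law.
- If $|y-x|\le\delta L$ and $x$ is farther from $L\mathbb Z$, translate so that $x\in[0,L]$. Then (3) and (6) give $m_L\ge f(u)b+(\psi(y)-\psi(x))_+-o(1)$.
- If $|y-x|>\delta L$, then $m_L\ge K|y-x|/2$, while $\tilde\psi(y)-\tilde\psi(x)\le(K/2-u+o(1))|y-x|$.

This proves (14).

Now fix $L$ and let $T\to\infty$ through multiples of $b$. We have $h_0=\tilde\psi+O(L)$ and $p_L\le K/2-u$. Comparison with the vertical path shows that a minimiser in (1) for $h_T(0)$ has at most $2T/u$ horizontal steps, with probability tending to 1. Lemma 4(b) and (14) then give
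$$J_L\ge f(u)-b^{-1}-b^{-0.4}.$$
Let $L\to\infty$, then $b\to\infty$, and finally $u\uparrow\min(\rho,\rho_c)$. ∎

## 7. The transition is of first order

In this section $K=1$, the rates are i.i.d. and nonconstant, and $r$ is the minimum of their support. Then $f^*=r/4$ [1, 16].

**Lemma 12.** For all large $b$,
$$P\Big(\min_ym(0,y,b)<rb/4+b^{0.9}\Big)\le b^{-3}.$$

*Proof.* Choose $r'>r$ with $P(\alpha_0\ge r')>0$. Call a column, and each vertex in it, *fast* if its rate is at least $r'$.

Put $t=2b$ and $k=\lceil rt/4+3t^{0.9}\rceil$. With probability at least $1-b^{-3}$, every $\ell=\lceil C\log k\rceil$ consecutive columns in $[-k,k]$ include a fast one. Fix such an $\alpha$, and suppose that the event in the lemma holds. We derive a contradiction.

By (3), $m(0,0,t)<rt/4+2t^{0.9}$. By (4), $P^\alpha(G(0,k)>t)\ge1-1/t$. Hence
$$E^\alpha G(0,k)\ge t-1\ge4k/r-Ck^{0.9}.$$
Rost's theorem [13] and superadditivity give $EG_r(0,k)\le4k/r$. By (7), the maximising path has on average at most $Ck^{0.9}$ fast vertices. So, with probability tending to 1,
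$$\text{some lattice path to }(0,k)\text{ has at most }k^{0.95}\text{ fast vertices and weight at least }4k/r-Ck^{0.9}.\tag{15}$$

We show that (15) is unlikely even after all weights are increased to rate-$r$ exponentials. Fix the set of fast vertices of the path, and cut the path at these vertices. Each segment stays in a prescribed strip of $w=2\ell+1$ columns.

Last-passage percolation in such a strip describes TASEP on $w-1$ sites, with bulk, entry and exit rates $r$. By [6], its stationary current is
$$r\,\frac{w+1}{4w-2}\ge\frac r4\Big(1+\frac1w\Big).$$
So the asymptotic weight per step in the strip is at most $\frac2r(1-\frac1{2w})$.

A segment of $s$ steps can be extended by at most $w$ steps to return to its starting column. By superadditivity, the expected maximal weight of the segment, without its first vertex, is at most $\frac2r(1-\frac1{2w})(s+w)$. The whole path has $2k-2$ steps. So the maximal weight $\Phi$ among paths with the prescribed fast vertices satisfies
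$$E\Phi\le4k/r-2k/(rw)+Cwk^{0.95}.$$

As a function of standard exponentials, $\Phi$ has gradient at most $C\sqrt k$ in $\ell^2$ and at most $C$ in $\ell^\infty$. The concentration inequality for the exponential measure [4] gives
$$P(\Phi>E\Phi+s)\le e^{-c\min(s^2/k,\,s)}.$$
So each choice of fast vertices realises (15) with probability at most $e^{-ck/w^2}$. There are at most $e^{Ck^{0.95}\log k}$ choices. The probability of (15) thus tends to 0, a contradiction. ∎

**Proof of Theorem 3.** Fix $0<\rho<\rho_c$, and let $v\in(0,1]$ be a supergradient of $f$ at $\rho$. We bound $v$ from below independently of $\rho$.

Put $J=f(\rho)<r/4$. By Theorem 2, $\rho\in\mathcal R$, so (6) provides a function $\psi$. Let $\gamma$ be a geodesic from $\mathbf 0$ to $(n,T)$, where $n=\lfloor vT\rfloor$. By (2), its cost is $JT+\psi(n)+o(T)$ in $L^1$. With probability tending to 1, it has at most $6T$ horizontal steps.

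Cut $\gamma$ at the times $s+b\mathbb Z$. Let piece $i$ run from $x_i$ to $x_{i+1}$ in time $d_i$. Its *defect* is
$$e_i=m(x_i,x_{i+1},d_i)-Jd_i-\psi(x_{i+1})+\psi(x_i),$$
which is nonnegative by (6). The $\psi$ terms telescope. So Lemma 4(b) gives, for large $b$ and uniformly in $s$,
$$E\sum_ie_i\le b^{-0.4}T+o(T).\tag{16}$$

Call $x$ *$b$-good* if $\min_ym(x,y,b)\ge Jb+b^{0.9}$. By Lemma 12, a site fails to be $b$-good with probability at most $b^{-3}$. By (3), every site is $b$-good once $(r/4-J)b\ge b^{0.9}$.

Let $S$ be a set of $b$-good sites, possibly depending on $\alpha$. By (3), $\psi$ increases by at least $-e_i$ along every piece. Along a piece of duration $b$ that starts in $S$, it increases by at least $b^{0.9}-e_i$. Put
$$O=\bigcup_{x\in S}[\psi(x),\psi(x)+b^{0.9}],\qquad\phi(z)=\int_0^z\mathbf 1_O.$$
The function $\phi$ is nondecreasing and 1-Lipschitz, with slope 1 on $O$. So the same two lower bounds hold for the increments of $\phi\circ\psi$. Summing them,
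$$b^{0.9}\,\#\{i:\ d_i=b,\ x_i\in S\}\le\phi(\psi(n))+\sum_ie_i\le\min\{n/2,\ b^{0.9}|S|\}+\sum_ie_i.$$
Integrate over $s\in[0,b)$ and use (16). The time $\tau(S)$ that $\gamma$ spends in $S$ satisfies
$$E\tau(S)\le\min\{b^{0.1}n/2,\ bE|S|\}+b^{-0.3}T+o(T).\tag{17}$$

Let $b_k=2^kb_0$, with $b_0$ large. Let $S_0$ be the set of $b_0$-good sites. For $k\ge1$, let $S_k$ consist of the sites of $[-6T,6T]$ that are $b_k$-good but not $b_{k-1}$-good. Then $E|S_k|\le CTb_k^{-3}$, with $C$ absolute. These sets cover $[-6T,6T]$, and the number of nonempty ones is bounded independently of $T$.

Apply (17) to $S_k$ with $b=b_k$, sum over $k$, divide by $T$, and let $T\to\infty$. This gives
$$1\le\tfrac12b_0^{0.1}v+\sum_{k\ge0}\big(b_k^{-0.3}+Cb_k^{-2}\big).$$
Choose $b_0$, depending only on the law of the rates, so that the sum is at most $1/2$. Then $v\ge b_0^{-0.1}$ for every $\rho<\rho_c$. Hence $f'(\rho_c-)\ge b_0^{-0.1}>0$. ∎

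Finally, let $j_N$ be the stationary current of TASEP on $\{1,\dots,N\}$ with bulk rates $\alpha_x$, entry rate $\alpha_0$ and exit rate $\alpha_N$.

**Corollary 13.** For all large $N$,
$$P\big(j_N\le r/4+\tfrac12N^{-0.1}\big)\le2N^{-2}.$$
This holds uniformly over the laws $(1-\varepsilon)\delta_1+\varepsilon Q$ with $0<\varepsilon\le1/2$, where $r=\inf\operatorname{supp}Q<1$. Thus assumption (H) of [1] always holds, and the dilute-limit theorems of [1] are unconditional.

*Proof.* Formula (1) holds for the open system, with paths confined to the columns $0,\dots,N$. Apply Lemma 12 with $b=N$ to each of these columns. Outside an event of probability at most $2N^{-2}$, Lemma 4(b) gives
$$j_N\ge r/4+N^{-0.1}-N^{-0.4}.$$
The constants in Lemma 12 depend only on $r$, $r'$ and a lower bound for $P(\alpha_0\ge r')$. Taking $r'=1$ gives the uniformity. ∎

## References

1. C. Bahadoran and T. Bodineau, Quantitative estimates for the flux of TASEP with dilute site disorder, *Electron. J. Probab.* 23 (2018), no. 44.
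2. C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada, Euler hydrodynamics for attractive particle systems in random environment, *Ann. Inst. H. Poincaré Probab. Statist.* 50 (2014); arXiv:1201.2160.
3. Y. Bakhtin and D. Dow, Differentiability of the shape function for directed polymers in continuous space, arXiv preprint (2023).
4. S. Bobkov and M. Ledoux, Poincaré's inequalities and Talagrand's concentration phenomenon for the exponential distribution, *Probab. Theory Related Fields* 107 (1997).
5. B. Dembin, D. Elboim and R. Peled, Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation, *Geom. Funct. Anal.* 34 (2024).
6. B. Derrida, M. R. Evans, V. Hakim and V. Pasquier, Exact solution of a 1D asymmetric exclusion model using a matrix formulation, *J. Phys. A* 26 (1993).
7. C. Janjigian, F. Rassoul-Agha and T. Seppäläinen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433 (2026).
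8. J. Krug, Phase separation in disordered exclusion models, *Braz. J. Phys.* 30 (2000).
9. C. Licea and C. M. Newman, Geodesics in two-dimensional first-passage percolation, *Ann. Probab.* 24 (1996).
10. T. S. Mountford, A coupling of infinite particle systems, *J. Math. Kyoto Univ.* 35 (1995).
11. OpenAI, manuscript on strict convexity and differentiability of the limit shape in planar first-passage percolation (October 2026), as described in [7].
12. A. F. Ramírez and S. R. S. Varadhan, Relative entropy and mixing properties of interacting particle systems, *J. Math. Kyoto Univ.* 36 (1996).
13. H. Rost, Non-equilibrium behaviour of a many particle process: density profile and local equilibria, *Z. Wahrsch. Verw. Gebiete* 58 (1981).
14. T. Seppäläinen, Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process, *Ann. Probab.* 27 (1999), 361–415.
15. T. Seppäläinen, Recent results and open problems on the hydrodynamics of disordered asymmetric exclusion and zero-range processes, arXiv:math/9906194.
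16. A. Sly, Note on the flux for TASEP with general disorder, arXiv preprint (2016).
17. G. Tripathy and M. Barma, Driven lattice gases with quenched disorder: exact results and different macroscopic regimes, *Phys. Rev. E* 58 (1998).
18. L. Wu, A new modified logarithmic Sobolev inequality for Poisson point processes and several applications, *Probab. Theory Related Fields* 118 (2000).
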